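# An inverse theorem for all directional Gowers norms over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H_1,\dots,H_k$ be arbitrary subspaces of a finite vector space over $\mathbb F_p$. We prove that a bounded function with large Gowers norm in the directions $H_1,\dots,H_k$ correlates with a product of $k$ phases, the $i$th being a polynomial phase on every coset of $H_i$. The degree depends only on $p$ and $k$. A refinement gives a necessary and sufficient condition for the norm to be large. This proves Milićević's inverse conjecture for directional norms, except for its prescribed degrees. We show that with those degrees the conjecture is false in every odd characteristic.

## 1. Introduction

Let $G$ be a finite vector space over $\mathbb F_p$, and let $H_1,\dots,H_k\le G$. The directional Gowers norm of $f:G\to\mathbb C$ is defined by
$$\|f\|_{U(H_1,\dots,H_k)}^{2^k}=\mathbb E_{x\in G,\ h_i\in H_i}\prod_{\omega\in\{0,1\}^k}\mathrm{Conj}^{|\omega|}f(x+\omega\cdot h).$$
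These norms control the configurations in the multidimensional Szemerédi theorem. If $M_0,\dots,M_k:V\to G$ are linear and $|f_i|\le1$, then Cauchy–Schwarz gives
$$\Big|\mathbb E_{x,t}\prod_{i=0}^kf_i(x+M_it)\Big|\le\|f_0\|_{U(H_1,\dots,H_k)},\qquad H_i=\operatorname{im}(M_i-M_0).$$
The inverse problem asks which functions with $|f|\le 1$ have norm bounded away from zero.

### Previous results

* When all $H_i=G$, the problem was solved by Bergelson, Tao and Ziegler [BTZ, TZ1, TZ2]. Quasipolynomial bounds are now known for $p\ge k$ [M2].
* For arbitrary subgroups of a compact abelian group, Austin [A1, A2] described the functions whose norm is $1$ or sufficiently close to $1$. Those of norm $1$ are the solutions of his partial difference equations.
* Milićević [M1] solved the problem for $U(G_1,\dots,G_j,G,\dots,G)$, where $G=G_1\oplus\dots\oplus G_j$ and $G$ occurs at most $p$ times. Leng [L] treats norms of this shape over the integers.

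To my knowledge the problem has remained open even for the directions $(1,0),(0,1),(1,1)$ in $\mathbb F_p^n\times\mathbb F_p^n$. This norm controls axis-parallel squares, and Austin calls it the first unresolved case. For general subspaces, Milićević proposed the following.

**Conjecture** [M1, Conjecture 5]. *For each sum $L$ of some of the $H_i$, let $m(L)=\#\{i:H_i\le L\}$. If $|f|\le1$ and $\|f\|_{U(H_1,\dots,H_k)}\ge\alpha$, then $|\mathbb E f\prod_Lu_L|\gg_{p,k,\alpha}1$, where on each coset of $L$ the function $u_L$ is a non-classical polynomial phase of degree at most $m(L)-1$.*

### New results

Write $\mathbb T=\mathbb R/\mathbb Z$ and $\chi(\theta)=e^{2\pi i\theta}$, and identify $\mathbb F_p$ with $\frac1p\mathbb Z/\mathbb Z$. A function $P$ with values in $\mathbb F_p$ has *degree at most $d$ along $H$* if, for every $x$, the map $t\mapsto P(x+t)$ is a polynomial of degree at most $d$ on $H$.

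**Theorem A.** *For every prime $p$ and every $k$ there is $d=d(p,k)$, and for every $\alpha>0$ there is $\gamma=\gamma(p,k,\alpha)>0$, with the following property. If $|f|\le1$ and $\|f\|_{U(H_1,\dots,H_k)}\ge\alpha$, then there are $P_i:G\to\mathbb F_p$, of degree at most $d$ along $H_i$, such that*
$$|\mathbb E_{x\in G}f(x)\chi(P_1(x)+\dots+P_k(x))|\ge\gamma .$$

Thus the conjecture holds with $d(p,k)$ in place of $m(L)-1$. Theorem A follows from a two-sided statement. The norm decomposes over the cosets of $\sum H_i$, so assume $G=\sum H_i$. Let $K$ be the kernel of the sum map $H_1\times\dots\times H_k\to G$, and put
$$\|f\|_*=\max_{Q_1,\dots,Q_k}\big|\mathbb E_{h_i\in H_i}f(h_1+\dots+h_k)\,\chi(Q_1(h)+\dots+Q_k(h))\big|.$$
Here $Q_i$ ranges over the $\mathbb F_p$-valued functions that do not depend on $h_i$ and have degree at most $d(p,k)$ along $K$.

**Theorem B.** *We have $\|f\|_*\le\|f\|_{U(H_1,\dots,H_k)}$. Conversely, if $|f|\le1$ and $\|f\|_{U(H_1,\dots,H_k)}\ge\alpha$, then $\|f\|_*\gg_{p,k,\alpha}1$.*

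**Theorem C.** *For every odd $p$, the conjecture with degrees $m(L)-1$ is false for $k=4$, even for functions of norm $1$.*

The proofs give no effective bound on $\gamma$, do not determine the least $d$, and do not cover $\mathbb Z/N\mathbb Z$. They do not use the classical inverse theorem.

### Method

The function $f(h_1+\dots+h_k)$ is a $K$-invariant weighted hypergraph. Its structured part can be expressed through invariant functions that each omit one $h_i$, provided we allow an auxiliary variable $\kappa_0\in K$. The task is to remove $\kappa_0$.

We regard invariant functions of $\kappa_0,\dots,\kappa_q$ as cochains, and approximate them by the coordinates of a finite simplicial set (§4). We then adjoin a cone point $*$, solving one coboundary equation at a time by polynomials. Finally we replace $\kappa_0$ by $*$ (§5).

Several ingredients adapt known ideas. The ultraproduct framework follows [ES, Sz]. Lemma 2.2 combines the finite-rank modules of Furstenberg and Zimmer [F, Z] with the commutator argument of Host and Kra [HK]. The triviality of small cocycles has antecedents in [AM, CS, EK]. Lemma 3.2 is in the spirit of Curtis's connectivity theorem [C]. The abelian obstructions in §4 resemble those of [GKK].

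Throughout, implied constants may depend on $p$ and $k$.

## 2. Invariant functions

A *space* is an ultraproduct of finite $\mathbb F_p$-vector spaces along a fixed nonprincipal ultrafilter, with its Loeb probability measure. Products of spaces carry their own Loeb measures. We use two standard facts (see [ES]). Fubini's theorem holds for these measures. A measurable map to a compact metric space agrees almost everywhere with the standard part of an internal map. We work modulo null sets.

Fix spaces $K,X_1,\dots,X_k$ and internal linear maps $K\to X_i$ with infinite images. Then $K$ acts on each $X_i$ by translation. For $e\subseteq[k]$ and $q\ge-1$, put
$$X_e=\prod_{i\in e}X_i,\qquad \Omega_{e,q}=X_e\times K^{q+1},$$
with variables $x_i$ $(i\in e)$ and $\kappa_0,\dots,\kappa_q$.

A function on $\Omega=\Omega_{e,q}$ is *invariant* if it is fixed by the diagonal action of $K$, or equivalently if it descends to $\Omega/K$. Let $I=I_{e,q}$ be the $\sigma$-algebra of invariant sets. A function *omits* a variable $s$ if it does not depend on $s$. Let $I^s$ be generated by the invariant functions that omit $s$. Write $V_s$ for the space in which $s$ ranges, and $\tau_h$ for translation by $h$.

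For a nonempty set $S$ of variables and bounded functions $\phi_\omega$, put
$$\Lambda_S\big((\phi_\omega)\big)=\mathbb E_{y\in\Omega,\ h\in\prod_{s\in S}V_s}\prod_{\omega\in\{0,1\}^S}\mathrm{Conj}^{|\omega|}\phi_\omega(y+\omega\cdot h).$$
Let $\|\cdot\|_S$ be the associated box seminorm. The average over $h$ of the factors with $\omega\ne0$ is a *dual function*. Let $B_S$ be generated by all functions that omit some variable in $S$, and put $Z_S=I\cap B_S$.

If $\|\phi\|_S=0$, then Cauchy–Schwarz shows that $\phi$ is orthogonal to every product of bounded functions each omitting a variable in $S$. These functions may involve further variables. Conversely, if $\mathbb E(\phi_0|B_S)=0$, then $\Lambda_S=0$, as one sees by fixing all $y_s+h_s$. In particular, dual functions are $B_S$-measurable. Since $B_S$ is preserved by translations, every bounded invariant $\phi$ satisfies
$$\|\phi\|_S=0\iff\mathbb E(\phi|Z_S)=0.\tag{2.1}$$
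It follows that the dual functions of invariant functions generate $Z_S$.

Subtracting $\kappa_v$ identifies $\Omega/K$ with the product of the remaining spaces. Applying the same facts on that product gives
$$Z_S=\bigvee_{s\in S}I^s\qquad\text{whenever some }\kappa_v\notin S.\tag{2.2}$$

**Lemma 2.1.** *Let $|S|\ge2$, $s\in S$ and $\phi\in L^\infty(Z_S)$. On $\Omega\times V_s$, the function $\phi(y+t)$ is an $L^2$-limit of finite sums $\sum a_i(y,t)g_i(y)$. Here $g_i\in L^\infty(Z_S)$, and $a_i$ is bounded and measurable, with $a_i(\cdot,t)\in L^\infty(Z_{S\setminus s})$ for almost every $t$.*

*Proof.* A dual function of invariant functions has the form $\phi(y)=\mathbb E_{h\in V_s}g(y+h)\Psi_h(y)$, where $\Psi_h$ is a dual function for $S\setminus s$. Hence
$$\phi(y+t)=\mathbb E_h\,g(y+h)\Psi_{h-t}(y+t).$$
Approximate this average by sampling finitely many $h$, and then apply $\mathbb E(\cdot|Z_S)$ in $y$. This proves the lemma for dual functions. The functions satisfying the conclusion form an algebra closed under conjugation and bounded $L^2$-limits. ∎

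**Lemma 2.2.** *Let $S'\subseteq S$ with $|S'|\ge2$. Put $Y=\bigvee_{s\in S'}Z_{S\setminus s}$ and $H=\prod_{s\in S'}V_s$. Then $Z_S$ is generated by functions $c:\Omega\to\mathbb T$ such that $\tau_hc-c$ is $Y$-measurable for all $h\in H$.*

We call the $Z_S$-measurable functions with this property *eigenfunctions*.

*Proof.* Note that $Y$ contains every set in $I$ that is fixed by $H$. Also, iterating Lemma 2.1 gives an approximation
$$\phi(y+h)\approx\sum a_i(y,h)g_i(y)\quad\text{in }L^2(\Omega\times H),\qquad a_i(\cdot,h)\in L^\infty(Y).\tag{2.3}$$
In particular, for bounded $\psi$, the function $\mathbb E(\tau_h\phi\cdot\psi|Y)(y)$ has a version jointly measurable in $(y,h)$.

*Commutators.* Call a bounded operator $a$ on $L^2(I)$ *vertical* if it commutes with $L^\infty(Y)$ and all $\tau_h$ $(h\in H)$, and both $a$ and $a^*$ preserve $L^\infty$. For $s\in S'$, let $\phi_s$ denote the entry of $\Lambda_S$ at the neighbour of $0$ in direction $s$. For invariant entries,
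$$\Lambda_S=\mathbb E_{h\in V_s}\int\phi_0\,\overline{\tau_h\phi_s}\,\Psi_h,\qquad\Psi_h\in L^\infty(Y).$$
So applying $a$ to $\phi_0$ has the same effect as applying $a^*$ to $\phi_s$. For vertical $a,b$ and distinct $s,s'\in S'$, we obtain
$$\Lambda_S(ab\phi_0,\phi_s,\phi_{s'},\dots)=\Lambda_S(\phi_0,a^*\phi_s,b^*\phi_{s'},\dots)=\Lambda_S(ba\phi_0,\phi_s,\phi_{s'},\dots).$$
Thus $[a,b]\phi_0\perp L^2(Z_S)$ for all bounded invariant $\phi_0$. Taking adjoints shows that every commutator of vertical operators annihilates $L^2(Z_S)$.

*A module of finite rank.* The $\sigma$-algebra $Z'$ generated by the eigenfunctions contains $Y$ and is preserved by $H$. Suppose that $Z'\ne Z_S$. Choose a nonzero $\phi\in L^\infty(Z_S)$ with $|\phi|\le1$ and $\mathbb E(\phi|Z')=0$. Define a positive operator $P$ on $L^2(Z_S)$ by
$$\langle P\psi,\psi\rangle=\mathbb E_{h\in H}\|\mathbb E(\psi\,\overline{\tau_h\phi}\,|Y)\|_2^2.$$
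It commutes with $L^\infty(Y)$ and $H$, annihilates $L^2(Z')$, and is nonzero by (2.3). For some $\lambda>0$, its spectral subspace $M$ for $[\lambda,\infty)$ is therefore a nonzero $H$-invariant $L^\infty(Y)$-module orthogonal to $L^2(Z')$.

The *rank* of a closed module is the supremum of those $m$ for which it contains $A_1,\dots,A_m$ with $\mathbb E(A_i\overline{A_j}|Y)=\delta_{ij}1_B$ for some non-null $B\in Y$. For such functions in $M$, Bessel's inequality gives
$$\lambda m\,\mu(B)\le\sum\langle PA_i,A_i\rangle\le\mu(B).$$
So $M$ has finite rank.

Choose a nonzero closed $H$-invariant submodule $M_0\subseteq M$ of least rank $m$. By countable patching, choose a column $A=(A_1,\dots,A_m)^{\mathsf T}$ in $M_0$ for which $B$ is largest. Then $B$ is fixed by $H$, and Gram–Schmidt shows that $A$ generates $1_BM_0$. Hence
$$\tau_hA=\rho_hA,\qquad \rho_h=\mathbb E(\tau_hA\cdot A^*|Y),$$
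where $\rho_h$ is unitary on $B$ and zero elsewhere. The function $|A|^2$ is fixed by $H$, so it is $Y$-measurable and equals $m1_B$. In particular $A$ is bounded, and $\rho$ is jointly measurable.

Every bounded $Y$-measurable matrix function $\Theta$ with $\tau_h\Theta=\rho_h\Theta\rho_h^*$ for all $h$ is scalar. To see this, we may take $\Theta$ Hermitian. Let $\Pi$ be its top eigenprojection where it is non-scalar, and zero elsewhere. The entries of $\Pi A$ generate an invariant submodule of rank less than $m$, so $\Pi=0$.

*The rank is one.* The matrix $\rho_h$ depends only on the image of $h$ in $\Omega/K$. Replace $H$ by its image, and write $\Omega/K=G'\oplus H$ internally. We have $\rho_{h+h'}(y)=\rho_{h'}(y+h)\rho_h(y)$. By Fubini, for almost every $t\in H$ the formula
$$U(g+t+h)=\rho_h(g+t)\qquad(g\in G',\ h\in H)$$
defines a measurable matrix function that is unitary on $B$ and zero elsewhere. It satisfies $\tau_hU=\rho_hU$ for almost every $h$, and hence for every $h$.

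For columns $U_i,U_j$, the matrix $\mathbb E(U_iU_j^*|Y)$ is scalar by the observation about $\Theta$, and its trace is $\delta_{ij}1_B$. So the $m^2$ entries of $\sqrt m\,U$ are conditionally orthonormal on $B$. For a constant matrix $R$, let $a_R$ be the $L^\infty(Y)$-linear operator that sends $U$ to $UR$ entrywise and vanishes on the orthogonal complement of the module generated by these entries. It is vertical, and $a_Ra_{R'}=a_{RR'}$.

The vector $w=U^*A$ is fixed by $H$, so it is $Y$-measurable, and it is nonzero on $B$. Since $A=Uw$, we have $a_RA=URw$. The commutator argument gives $Rw=0$ for every traceless $R$. Therefore $m=1$. Now $A+1_{B^c}=\chi(c)$ for an eigenfunction $c$, contradicting $A\perp L^2(Z')$. ∎

## 3. Finite models

We use standard facts about simplicial sets; see [May]. All our simplicial sets have finitely many simplices in each dimension. A $q$-cochain is a function on $q$-simplices, and $\delta$ is the usual coboundary. Normalized cochains, which vanish on degenerate simplices, compute the same cohomology.

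A *model* is a simplicial set built from a point by adding finitely many *layers*. Adding a layer of degree $q\ge0$ to $\mathcal Y$ produces a simplicial set whose $j$-simplices are pairs $(y,u)$. Here $y\in\mathcal Y_j$, and $u$ assigns a vector in $\mathbb F_p^r$ to each $(q+1)$-subset of $\{0,\dots,j\}$. There are two kinds of layer.

* In a *free* layer, $u$ is arbitrary.
* In a *constrained* layer, we require $\delta u=\Phi(y)$ on every $(q+2)$-subset, where $\Phi$ is a given normalized $\mathbb F_p^r$-valued $(q+1)$-cocycle on $\mathcal Y$.

Simplicial operators act by pullback, with $u$ regarded as a normalized cochain on $\Delta^j$. A layer is a fibration. Its fibre is contractible in the free case and is the Eilenberg–MacLane space $\mathrm K(\mathbb F_p^r,q)$ in the constrained case. The entries of the vectors $u(\sigma)$ are the *coordinates*. We allow $r=0$, and we never bound $r$.

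A map from an ordered simplicial complex to $\mathcal Y$ is an assignment of simplices compatible with faces. Models and their components have the following property.

> **(U)** If $\Sigma\subseteq\Sigma'$ are nonempty, finite, contractible ordered complexes, then all maps $\Sigma\to\mathcal Y$ have the same positive number of extensions to $\Sigma'$.

Indeed, $H^*(\Sigma',\Sigma)=0$, so in each constrained layer the extensions form a coset of the space of relative cocycles. For a finite vector space $V$, property (U) also holds for the simplicial set $EV$ whose set of $j$-simplices is $V^{j+1}$.

Property (U) implies that *the endpoint of a uniformly random edge from a given vertex is uniform on the vertices of its component.* To see this, extend any edge uniformly to a triangle. The last vertex has the endpoint law of each of the first two vertices, so this law is constant on the component. A uniform edge of the component has uniform endpoints, which proves the claim.

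### Small cocycles

Let a finite group $\Gamma$ act on $\mathcal Y$, freely on vertices. Let $M$ be either $\mathbb T$, with trivial action and $|\cdot|$ the distance to $0$, or any $\Gamma$-module, with $|m|=1$ for $m\ne0$. For a cochain $z$, write $\|z\|=\mathbb E|z|$, the average being over all simplices of the relevant dimension.

**Lemma 3.1.** *Let $\mathcal Y$ be connected and satisfy (U). For $q\ge1$ there are $\varepsilon_q,C_q>0$, depending only on $q$, with the following properties.*

(a) *Every equivariant $q$-cocycle $z$ with $\|z\|\le\varepsilon_q$ equals $\delta b$ for an equivariant $b$ with $\|b\|\le C_q\|z\|$.*

(b) *Every equivariant $(q-1)$-cochain $F$ is within $C_q\|\delta F\|$ of an equivariant cocycle.*

*Proof.* Part (b) follows from (a) applied to $\delta F$. If $\|\delta F\|>\varepsilon_q$, use the zero cocycle and enlarge $C_q$.

For (a), define complexes indexed by nonempty sets $a$ of vertices. Put
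$$\Sigma^\circ(a)=\Delta^a\cup\bigcup_{\emptyset\ne a'\subsetneq a}\Sigma(a'),$$
and let $\Sigma(a)$ be the cone over $\Sigma^\circ(a)$ with a new last vertex $w_a$. Both are contractible, since they arise from $\Delta^a$ by successively coning off contractible subcomplexes. The vertices $w_{a'}$ span the barycentric subdivision $\operatorname{sd}(a)$. For $\dim a=j$, the recursion $h(a)=(-1)^{j+1}(a-h\partial a)*w_a$ defines chains in $\Sigma(a)$ satisfying
$$\partial h+h\partial=\mathrm{id}-\operatorname{sd}.$$

For a $j$-simplex $y$ of $\mathcal Y$ with $j\le q$, let $m(y)$ be the mean of $|z|$ over the $q$-simplices with initial face $y$. Call $y$ *light* if $m(y)\le\theta_j$, where $\theta_{-1}=\|z\|$ and $\theta_j=2(j+1)!\,\theta_{j-1}$.

By induction on $j\le q$, we extend each $j$-simplex $\Delta^a\to\mathcal Y$ to $\Sigma(a)$ so that all $j$-simplices of $\operatorname{sd}(a)$ are light. The choices for its faces already give a map on $\Sigma^\circ(a)$. Extend it uniformly at random. By (U), for each simplex $\nu$ of $\Sigma^\circ(a)$, the simplex $\nu*w_a$ is a uniform extension of $\nu$. For $j=0$, the vertex $w_a$ is uniform by connectedness. By Markov's inequality, all $(j+1)!$ simplices in question are light with probability at least $1/2$. Condition on this event. Make these choices independently on the $\Gamma$-orbits of simplices, and extend them equivariantly.

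The homotopy formula gives $z=\delta b+z'$, where $b=z\circ h$ and $z'=z\circ\operatorname{sd}$. Lightness gives $\sup|z'|=O_q(\|z\|)$.

For a uniform $(q-1)$-simplex, each simplex occurring in its image under $h$ consists of a nonempty face of it followed by cone points of faces of increasing dimension. Given the lower-dimensional choices, each cone point has at most twice the uniform conditional law. So each of these simplices has law at most $2^q$ times the uniform law. Some outcome of the choices therefore has $\|b\|=O_q(\|z\|)$.

For discrete $M$ and small $\varepsilon_q$, we have $z'=0$. For $M=\mathbb T$, the cocycle $z'$ lifts to a small real cocycle. It is then the coboundary of $\nu\mapsto(-1)^q\,\mathbb E\,z'(\nu*w)$, where the average is over all extensions of $\nu$ by a last vertex. ∎

### Bounds independent of the number of coordinates

**Lemma 3.2.** *Let $\mathcal Y$ be a component of a model with at most $\ell$ layers, and let $1\le j\le k$.*

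(a) *Suppose that on $\mathcal Y$ each defining cocycle $\Phi$ is a polynomial of degree at most $d$ in the preceding coordinates. Then every class in $H^j(\mathcal Y,\mathbb F_p)$ has a normalized representative of degree $O_{\ell,d}(1)$ in the coordinates.*

(b) *In all cases, $H^j(\mathcal Y,\mathbb T)$ is annihilated by $p^N$ for some $N=O_\ell(1)$.*

*Proof.* A *chart* consists of connected simplicial $\mathbb F_p$-vector spaces $V^1,\dots,V^m$ and bijections $\mathcal Y_i\cong\bigoplus_wV^w_i$ for all $i$, subject to the following condition. Give linear forms on $V^w$ weight $w$. We require the $V^w$-component of each simplicial operator of $\mathcal Y$ to be the corresponding operator of $V^w$, plus terms of weighted degree less than $w$.

Given a chart, weighted degree filters the cochains of $\mathcal Y$. The associated graded object $\mathrm{gr}$ is the symmetric algebra on $(\bigoplus V^w)^*$ modulo $p$th powers. By the Dold–Kan correspondence, each $V^w$ is a direct sum of a contractible summand and copies of $\mathrm K(\mathbb F_p,i)$ with $i\ge1$. By the Eilenberg–Zilber and Künneth theorems, $H^*(\mathrm{gr})$ is the tensor product of the contributions of these summands.

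A contractible summand contributes only constants, because functors preserve simplicial homotopies. A copy of $\mathrm K(\mathbb F_p,i)$ contributes only constants in dimensions below $i$, and polynomials of degree at most $(p-1)\binom ni$ in dimension $n$. For $i=1$ and $1\le a<p$, the $1$-cochain $x^a$ is a cocycle only if $a=1$. Consequently:

* $H^0(\mathrm{gr})$ consists of constants;
* $H^1(\mathrm{gr})$ is represented by linear forms;
* $H^j(\mathrm{gr})$ vanishes in weights above $m(p-1)j2^j$.

Subtracting coboundaries to remove leading terms shows that every class in $H^j(\mathcal Y,\mathbb F_p)$ has a representative of weight at most $m(p-1)j2^j$. It can be normalized within that level of the filtration.

To prove (a), it now suffices to construct a chart with $m=O_{\ell,d}(1)$ such that the chart coordinates and the original coordinates are polynomials of degree $O_{\ell,d}(1)$ in each other. We add one layer at a time.

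For a free layer, add the simplicial vector space of $q$-cochains, in weight $1$. For a constrained layer with $q\ge1$, add the simplicial vector space of $q$-cocycles, in a weight greater than that of $\Phi$. Use the values $u(\sigma)$ with $0\in\sigma$ as chart coordinates. The other values are linear combinations of these and of values of $\Phi$.

A constrained layer with $q=0$ is a covering. The entries of $\Phi$ span a subspace of $H^1$ of the preceding component. Filter this subspace by the least weight of a representative. Choose an adapted basis, with representatives $\varphi_1,\dots,\varphi_s$ of least weights $w_1,\dots,w_s$. We may take their leading terms $\lambda_i$ to be linear, and adaptedness makes these independent in $H^1(\mathrm{gr})$.

Write $\Phi=L\varphi+\delta\Psi$, with $L$ linear and injective. Since $H^0(\mathrm{gr})$ consists of constants, the weight of $\Psi$ is at most that of $\delta\Psi$. Each component of the covering has the form
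$$u=\Psi+u_0+Lu',\qquad\delta u'=\varphi,$$
with $u_0$ constant. Use $u'_i(0)$ as a new chart coordinate of weight $w_i$. This replaces each $V^w$ by the linear covering defined by the $\lambda_i$ of weight $w$, which is connected by independence. This proves (a).

If $\Phi-\Phi'=\delta\Psi$ with all three cochains normalized, then $u\mapsto u-\Psi$ is an isomorphism between the corresponding layers. Applying (a) successively therefore shows that
$$\text{after such substitutions, every }\Phi\text{ has degree }O_\ell(1)\text{ on each component.}\tag{3.1}$$

So $\mathcal Y$ always has a chart with $m=O_\ell(1)$. The chart exhibits $\mathcal Y$ as a tower of $m$ principal fibrations with connected fibres $V^w$. The integral homology groups of $\mathrm K(\mathbb F_p,i)$ in positive degrees are finite $p$-groups, and they vanish below degree $i$. By Künneth, the integral homology of $V^w$ in degrees $1,\dots,k$ is annihilated by $p^{O(1)}$, however many summands it has. The Serre spectral sequence shows that $H_j(\mathcal Y,\mathbb Z)$ is annihilated by $p^{O_\ell(1)}$. Its Pontryagin dual is $H^j(\mathcal Y,\mathbb T)$. ∎

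### Polynomial primitives

On the spaces $\Omega_{e,q}$, let $d_v$ delete $\kappa_v$, and put $\delta z=\sum_v(-1)^vz\circ d_v$. For $b$ on $\Omega_{e,-1}$, this means $\delta b(x,\kappa_0)=b(x)$. Degree along $K$ refers to the diagonal action.

**Lemma 3.3.** *Let $q\ge0$, and let $z$ be a function on $\Omega_{e,q}$ with $\delta z=0$ almost everywhere.*

(a) *If $z$ is internal and $\mathbb F_p$-valued, with degree at most $d$ along $K$, then $z=\delta b$ almost everywhere for an internal $b$ of degree at most $d+p-1$ along $K$.*

(b) *If $z$ is invariant and $\mathbb T$-valued, then $pz=\delta b$ almost everywhere for an invariant $b$.*

*Proof.* We work in the finite factors of the ultraproduct. Let $\Gamma\le K$ be the kernel of the action on $X_e$. Equivariant cochains on $EK$ compute the cohomology of $\Gamma$. Let $\mathrm{Poly}_d$ be the module of polynomials of degree at most $d$ on $K$. We first claim that
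$$H^q(\Gamma,\mathrm{Poly}_d)\longrightarrow H^q(\Gamma,\mathrm{Poly}_{d+p-1})\quad\text{is zero for }q\ge1.\tag{3.2}$$

Let $A$ be the space of functions $\mathbb F_p\to\mathbb F_p$, with basis $b_a(x)=\binom xa$ for $0\le a<p$. Let $\nabla$ be the difference operator, so that $\nabla b_a=b_{a-1}$. The periodic resolution of the cyclic group gives the complex
$$A\xrightarrow{\nabla}A\xrightarrow{\nabla^{p-1}}A\xrightarrow{\nabla}\cdots.$$
It has a contracting homotopy $s$ onto the constants in degree zero. In odd degrees, $s$ sends $b_a$ to $b_{a+1}$ for $a<p-1$. In positive even degrees, it sends $b_0$ to $b_{p-1}$. It kills the other basis vectors. Let $\pi$ be the corresponding projection onto the constants.

Choose a basis of $K$ extending one of $\Gamma$. The cohomology of $\Gamma$ with coefficients in all functions on $K$ is computed by a tensor product of these complexes and further copies of $A$. Restricting the polynomial degree gives the complex for $\mathrm{Poly}_d$. The tensor homotopy $\sum\pi\otimes\dots\otimes\pi\otimes s\otimes1\otimes\dots\otimes1$ raises degree by at most $p-1$. This proves (3.2).

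For (a), choose one point $x$ in each $K$-orbit in $X_e$, and put
$$\hat z_x(\kappa_0,\dots,\kappa_q)(t)=z(x+t,\kappa_0+t,\dots,\kappa_q+t).$$
This identifies functions of degree at most $d$ along $K$ with families of $\Gamma$-equivariant $\mathrm{Poly}_d$-valued cochains. A nonzero polynomial of degree at most $d$ is nonzero on a proportion at least $p^{-d}$ of $K$. Hence $\mathbb E_x\|\delta\hat z_x\|\to0$ along the ultrafilter. By Lemma 3.1(b), a change on a proportion $o(1)$ of the arguments makes every $\hat z_x$ a cocycle. If $q\ge1$, apply (3.2). If $q=0$, each cocycle is a constant $\Gamma$-invariant polynomial, and these polynomials define $b$.

For (b), take an internal invariant lift of $z$, and correct it to a cocycle in the same way. For $q\ge1$, the group $H^q(\Gamma,\mathbb T)$ is annihilated by $p$, by Künneth. For $q=0$, a cocycle omits $\kappa_0$. ∎

## 4. Approximation by towers

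A *type* is a pair $(e,q)$ with $q\ge0$ and $|e|+q\le k-1$. Order the types first by $e$, using a linear order that extends inclusion, and then by $q$. A *parameter for $e$* is a finite-valued invariant function on $X_e$.

A *tower* is a finite sequence of layers of nondecreasing types. A layer of type $(e,q)$ is a free or constrained layer of degree $q$, together with an invariant function $u:\Omega_{e,q}\to\mathbb F_p^r$. Both $r$ and $\Phi$ may depend on a parameter for $e$. We require $\Phi$ to be a cocycle on the model formed by the preceding layers of types $(a,\cdot)$ with $a\subseteq e$.

Thus each $x\in X_{[k]}$ determines a model $\mathcal Y(x)$. The layers with $a\subseteq e$ form a model $\mathcal Y^e(x)$, which depends only on a parameter for $e$. Finally, we require equidistribution.

> **(E)** For every $j$ and almost every $(x,\kappa_0)$, choose $\kappa_1,\dots,\kappa_j$ at random and evaluate each $u$ on all increasing subtuples of $(\kappa_0,\dots,\kappa_j)$ of the appropriate length. The result is a $j$-simplex of $\mathcal Y(x)$, uniform among those with the given initial vertex.

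By the consequence of (U) proved in §3, for almost every $x$ this simplex is uniform on one component of $\mathcal Y(x)$. The same holds for $\mathcal Y^e(x)$, since $\mathcal Y(x)$ is obtained from it by adding layers. The component of $\mathcal Y^e(x)$ that occurs is a parameter for $e$.

A *tower function* on $\Omega_{e,j}$ is a function of a parameter for $e$ and of the $j$-simplex in $\mathcal Y^e(x)$. It is a *tower cocycle* if it is given by a cocycle on $\mathcal Y^e(x)$ for each value of the parameter. By (E), its norm $\|F\|=\mathbb E|F|$ is the average of its norms on the components that occur.

**Proposition 4.1.** *Given finitely many invariant functions, each on a space $\Omega_{e,q}$ with $(e,q)$ a type, there is a tower with $O(1)$ layers whose tower functions approximate all of them in measure to any prescribed accuracy. No type later than those in the list is needed. Within each type, the constrained layers come first.*

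*Proof.* We induct on the last type $(e,q)$ in the list. The type $(\emptyset,0)$ needs no layers, because $I_{\emptyset,0}$ is trivial. For any other type, let $S_{\rm all}$ be the set of all variables of $\Omega=\Omega_{e,q}$, and put
$$D=\bigvee_{s\in S_{\rm all}}I^s,\qquad W=Z_{S_{\rm all}}.$$
Then $I_{e,-1}\subseteq D\subseteq W\subseteq I$.

Call a $\sigma$-algebra $\mathcal C$ with $D\subseteq\mathcal C\subseteq I$ *approximable* if the proposition holds for lists of $\mathcal C$-measurable functions and functions of earlier types, using towers whose functions $u$ of type $(e,q)$ are $\mathcal C$-measurable. Call it *good* if, in addition:

* only constrained layers of type $(e,q)$ are needed;
* $\mathcal C\subseteq W$;
* $\mathcal C$ is preserved by translation of each $\kappa_v$ separately.

By induction, $D$ is good. We will enlarge it $O(1)$ times.

Let $\mathcal C^1$ be the $\sigma$-algebra on $\Omega_{e,q+1}$ generated by all $d_v^{-1}\mathcal C$ and all $I_{a,q+1}$ with $a\subsetneq e$. Each such $(a,q+1)$ is an earlier type. So if $\mathcal C$ is approximable, its towers also approximate $\mathcal C^1$-measurable functions. Their tower functions on $\Omega_{e,q}$ and $\Omega_{e,q+1}$ are measurable for $\mathcal C$ and $\mathcal C^1$ respectively.

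**Step 1: rigidity.** *Let $\mathcal C$ be approximable. Let $z$ be $\mathcal C^1$-measurable, with values in $\mathbb T$ or $\mathbb F_p^r$, and suppose $\delta z=0$. If one of the towers for $\mathcal C$ approximates $z$ to within $\eta$ in norm, then*
$$z=\Phi+\delta b$$
*outside a set in $I_{e,-1}$ of measure $O(\eta)$. Here $\Phi$ is a cocycle of that tower, $b$ is $\mathcal C$-measurable, and $\|b\|=O(\eta)$.*

If $F$ is a tower function with $\|z-F\|\le\eta$, then $\|\delta F\|=O(\eta)$. Apply Lemma 3.1(b), with trivial $\Gamma$, on each component that occurs, and use zero on the other components. This gives a tower cocycle $\Phi$ such that $z_1=z-\Phi$ has norm at most $\eta_1=O(\eta)$.

The same argument, with another tower, gives a tower cocycle $\Phi_1$ with $\|z_1-\Phi_1\|\le\eta_1/2$. Outside a set $E_1\in I_{e,-1}$ of measure $O(\eta_1)$, the norm of $\Phi_1$ on the relevant component is at most $\varepsilon_{q+1}$. There Lemma 3.1(a) gives $\Phi_1=\delta b_1$, for a tower function $b_1$ of norm $O(\eta_1)$.

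Repeat with the cocycle $z_2=(z_1-\delta b_1)1_{E_1^c}$, whose norm is at most $\eta_1/2$, and continue. The sum $b=\sum b_i$ and the exceptional set $\bigcup E_i$ have the required properties.

**Step 2: a dichotomy.** *Let $\mathcal C$ be good, and let $c:\Omega\to\mathbb T$ be invariant, with $\delta c$ measurable for $\mathcal C^1$. Then $\tau_tc-c$ is $\mathcal C$-measurable for every translation $t$ of a variable $\kappa_v$. Moreover, $\mathbb E(\chi(c)|\mathcal C)=1_B\chi(c)$ for some $B\in I_{e,-1}$.*

On $\Omega_{e,q+1}$, use the coordinates
$$y=d_{v+1}(x,\kappa),\qquad t=\kappa_{v+1}-\kappa_v.\tag{4.1}$$
Then $c\circ d_v-c\circ d_{v+1}=(\tau_tc-c)(y)$. For almost every fixed $t$, each generator of $\mathcal C^1$ becomes a $\mathcal C$-measurable function of $y$. Each remaining term of $\delta c$ becomes an invariant function that omits a variable. So $\tau_tc-c$ is $\mathcal C$-measurable for almost every $t$. These $t$ form a subgroup, so this holds for every $t$.

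It follows that $\psi=\chi(-c)\mathbb E(\chi(c)|\mathcal C)$ is unchanged by translation of each $\kappa_v$. Hence $\psi$ is $I_{e,-1}$-measurable. On $B=\{\psi\ne0\}$, the function $\chi(c)$ is therefore $\mathcal C$-measurable, and so $\psi=1$ there.

**Step 3: adding a constrained layer.** *Let $\mathcal C$ be good. Let $\mathcal C^+$ be generated by $\mathcal C$ and all $W$-measurable $u:\Omega\to\mathbb F_p$ for which $\delta u$ is $\mathcal C^1$-measurable. Then $\mathcal C^+$ is good, with one more layer.*

Step 2 shows that $\mathcal C^+$ is preserved by the required translations. Approximate the given $\mathcal C^+$-measurable functions by functions of a vector $u=(u_1,\dots,u_r)$ of such generators and of finitely many finite-valued $\mathcal C$-measurable functions.

Apply Step 2 to each $\lambda\cdot u$. The resulting sets $B$ define a parameter for $e$. On each of its cells, the $\lambda$ for which $\lambda\cdot u$ is $\mathcal C$-measurable form a subspace. Add these combinations to our list of $\mathcal C$-measurable functions, and retain a complement. Allowing $r$ to depend on the parameter, we may thus assume that
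$$\mathbb E(\chi(\lambda\cdot u)|\mathcal C)=0\qquad(\lambda\ne0).\tag{4.2}$$

Choose a tower that approximates $\delta u$ and the other functions in the list. By Step 1, $\delta(u-b)=\Phi$ outside a small set in $I_{e,-1}$, where $b$ is $\mathcal C$-measurable and has small support. Add a constrained layer with function $u-b$, taking $r=0$ on the exceptional set. Subtract a tower function if necessary, so that $\Phi$ is normalized. The new tower gives the required approximations. The function of its last layer, which we again call $u$, still satisfies (4.2).

It remains to verify (E). In a constrained layer, the values on subsets containing $0$ parametrize the lifts of a simplex. For $q=0$, this already proves (E).

For $q\ge1$, we must show that the values $u(\sigma)$ with $0\in\sigma$ are independent and uniform, conditionally on $(x,\kappa_0)$ and the old simplex. Work on a cell of all the parameters. By Fourier expansion, it suffices to show that
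$$\mathbb E\ \psi(x,\kappa_0)\,\Pi\prod_{\sigma\ni0}\chi(\lambda_\sigma\cdot u(\sigma))=0\tag{4.3}$$
whenever some $\lambda_\sigma\ne0$. Here $\psi$ is bounded, and $\Pi$ is a product of functions of individual old coordinates. For the old layers of type $(e,q)$, which are constrained, we need only the coordinates on subsets containing $0$.

Fix $\sigma$ with $\lambda_\sigma\ne0$, and put
$$S=\{x_i:i\in e\}\cup\{\kappa_v:v\in\sigma\setminus0\}.$$
Every other factor of (4.3) either omits a variable in $S$ or is a $\mathcal C$-measurable function of $(x_e,\kappa_\sigma)$. Indeed, $\psi$ omits a $\kappa_v\in S$, and a coordinate of earlier type $(a,\cdot)$ with $a\ne e$ omits an $x_i\in S$. A coordinate of type $(e,\cdot)$ that omits no variable in $S$ must be evaluated on $\sigma$ or on $\sigma\setminus0$.

The product of $\chi(\lambda_\sigma\cdot u(\sigma))$ with the $\mathcal C$-measurable factors is orthogonal to $D$, by (4.2). Its $S$-seminorm vanishes by (2.1) and (2.2). This proves (4.3).

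**Step 4: torsion.** *Let $\mathcal C$ be good. After $O(1)$ applications of Step 3, every $W$-measurable $c:\Omega\to\mathbb T$ with $\mathcal C^1$-measurable $\delta c$ becomes measurable.*

By Step 1, $\delta c=\Phi+\delta b$ outside an arbitrarily small set $E\in I_{e,-1}$. Lemma 3.2(b) gives $p^N\Phi=\delta\Psi$, with $N=O(1)$ and $\Psi$ a tower function. Hence $1_{E^c}(p^N(c-b)-\Psi)$ is an invariant cocycle. By Lemma 3.3(b), $p$ times this cocycle is $D$-measurable. Letting $\mu(E)\to0$ shows that $p^{N+1}c$ is $\mathcal C$-measurable.

Now suppose that $pc$ is $\mathcal C$-measurable. Choose a $\mathcal C$-measurable $c_0$ with $pc_0=pc$. Then $c-c_0$ is one of the generators of $\mathcal C^+$, so $c$ is $\mathcal C^+$-measurable. Applying this observation successively to $p^Nc,p^{N-1}c,\dots,c$ proves the claim.

**Step 5: $W$ is good.**

Let $c$ be an eigenfunction as in Lemma 2.2, with $\kappa_v\in S'$. Use the coordinates (4.1), and regard $S\setminus\kappa_v$ as a set of variables on $\Omega_{e,q+1}$. We claim that
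$$c\circ d_v-c\circ d_{v+1}\quad\text{is measurable for}\quad d_{v+1}^{-1}Y\ \vee\bigvee_{s\in S\setminus\kappa_v}I^s_{e,q+1}.\tag{4.4}$$
Indeed, by Lemma 2.1, the function
$$\chi(\tau_tc-c)=\mathbb E\big(\tau_t\chi(c)\cdot\chi(-c)\,\big|\,Y\big)$$
is a limit of sums $\sum a_i(y,t)\,\mathbb E(g_i\chi(-c)|Y)(y)$. On $\Omega_{e,q+1}$, the function $a_i-\mathbb E(a_i|Z_{S\setminus\kappa_v})$ has zero $(S\setminus\kappa_v)$-seminorm, and so do almost all its slices at fixed $t$. It is therefore orthogonal to $a_i$, and so it vanishes. Now (2.2) gives (4.4).

*The case $q=0$.* Enumerate $e=\{i_1,\dots,i_m\}$, and put $S_j=\{\kappa_0,x_{i_1},\dots,x_{i_j}\}$. We have $Z_{S_0}\subseteq D$. Suppose that $Z_{S_{j-1}}$ lies in a good $\mathcal C$. Apply Lemma 2.2 with $S=S_j$ and $S'=\{\kappa_0,x_{i_j}\}$. By (2.2), $Y\subseteq\mathcal C$. So (4.4) shows that $\delta c$ is $\mathcal C^1$-measurable for every eigenfunction $c$. By Step 4, $Z_{S_j}$ lies in a good $\sigma$-algebra. After $m$ steps we reach $W$.

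*The case $q\ge1$.* Apply Lemma 2.2 with $S=S_{\rm all}$ and $S'=\{\kappa_0,\dots,\kappa_q\}$. By (2.2), $Y=D$. By Step 4, it suffices to show that $\delta c$ is $D^1$-measurable for every eigenfunction $c$.

Put $J_v=d_v^{-1}I$ for $0\le v\le q+1$. We show that for each $w$, the $\sigma$-algebras $J_v$ with $v\ne w$ are conditionally independent over $D^1$. Let $\phi\in L^\infty(J_v)$ be orthogonal to $d_v^{-1}D$, and let $R$ be the set of variables other than $\kappa_v$ and $\kappa_w$. The $\sigma$-algebra $D^1$ is generated by invariant functions that omit one $x_i$ or two of the $\kappa$'s. So each generator of $D^1\vee\bigvee_{v'\ne v,w}J_{v'}$ either omits a variable in $R$ or is $d_v^{-1}D$-measurable. By (2.1) and (2.2), $\phi$ is orthogonal to all products of these generators. This proves the conditional independence.

By (4.4), for every $0\le v\le q$, the function $\delta c$ is measurable for
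$$D^1\vee\bigvee_{v'\ne v,v+1}J_{v'}.\tag{4.5}$$
Taking $v=0$ shows that it is measurable for $D^1\vee\bigvee_{v'>1}J_{v'}$. Suppose it is measurable for $D^1\vee\bigvee_{v'>v}J_{v'}$, where $1\le v\le q$. Neither this join nor (4.5) uses $J_v$. By conditional independence, their intersection is $D^1\vee\bigvee_{v'>v+1}J_{v'}$. Induction on $v$ shows that $\delta c$ is $D^1$-measurable.

**Step 6: adding a free layer.**

Up to a small error, the remaining functions of type $(e,q)$ are functions of a single invariant $\phi:\Omega\to\{1,\dots,m\}$.

Each $V_s$ has infinite image in $\Omega/K$. For $s=\kappa_0$ and $q=0$, this uses $e\ne\emptyset$ and the assumption on the maps $K\to X_i$. In all other cases $V_s$ embeds. So the vertices of a random $S_{\rm all}$-box are almost surely distinct in $\Omega/K$.

On the finite factors of $\Omega/K$, choose independent uniform values $\theta\in[0,1)$. For an integer $n\ne0$, the expected box average of $\chi(n\theta)1_{\phi=a}$ is at most the probability that two vertices of a box coincide. Sum over $a$, and over $n$ with weights $2^{-|n|}$. We obtain an invariant $\theta$ for which all these seminorms vanish. Thus $\theta$ is uniform and independent of $W\vee\sigma(\phi)$.

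Put $\pi_a=\mathbb P(\phi=a|W)$ and
$$\xi=\sum_{a<\phi}\pi_a+\theta\pi_\phi.$$
Then $\xi$ is uniform and independent of $W$, and $\phi$ is determined by $\xi$ and the $\pi_a$. So for large $r$, the function $\phi$ is approximated by a function of the first $r$ base-$p$ digits $u$ of $\xi$ and of finitely many finite-valued $W$-measurable functions. Approximate the latter, and the functions of earlier types, using Step 5. Then add $u$ as a free layer.

Property (E) is checked as in (4.3), now allowing every $\sigma\ne\{0\}$. Fix $\sigma$ with $\lambda_\sigma\ne0$. Every other factor either omits one of the variables $(x_e,\kappa_\sigma)$ or is a $W$-measurable function of them. Since $\mathbb E(\chi(\lambda_\sigma\cdot u)|W)=0$, the average vanishes by (2.1). ∎

## 5. Proofs of Theorems A and B

**Theorem 5.1.** *There is $d=d(p,k)$ such that, on $X_{[k]}$, the $\sigma$-algebra $Z_{\{x_1,\dots,x_k\}}$ is contained in the $\sigma$-algebra generated by the internal functions $X_a\to\mathbb F_p$, $a\subsetneq[k]$, of degree at most $d$ along $K$.*

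*Proof.* Let $f\in L^\infty(Z_{\{x_1,\dots,x_k\}})$ and $\varepsilon>0$. Regard $f$ as a function on $\Omega_{[k],0}$. By (2.2), it is measurable for $\bigvee_iI_{[k]\setminus i,0}$. Proposition 4.1 gives a tower with $O(1)$ layers and a function $F$ such that
$$\|f(x)-F(\omega(x),y(x,\kappa_0))\|_2\le\varepsilon.\tag{5.1}$$
Here $y(x,\kappa_0)$ is the vertex of $\mathcal Y(x)$, and $\omega$ is a tuple of parameters for proper subsets of $[k]$, including those that determine $\mathcal Y(x)$. Average over $\kappa_0$. By (E), this replaces $F(\omega,\cdot)$ by its mean on each component. So we may assume that $F(\omega,\cdot)$ is constant on components.

Make the substitutions (3.1) one layer at a time. For a layer of type $(e,q)$, do this on the preceding part of $\mathcal Y^e(x)$, so that the result is again a tower. Each $\Phi$ is now, on the component that occurs, a polynomial of degree $O(1)$ whose coefficients depend on a parameter for $e$. Choose internal, exactly invariant representatives of all the parameters and all the functions $u$.

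We now adjoin a last vertex $*$. For each layer of type $(e,q)$, we construct an internal function $u^*$ on $\Omega_{e,q-1}$, of degree $O(1)$ along $K$. It will give the value of that layer on $(\kappa_0,\dots,\kappa_{q-1},*)$. We require that, with these values, $(\kappa_0,\dots,\kappa_j,*)$ almost surely defines a simplex of $\mathcal Y(x)$ for every $j$.

For a free layer, take $u^*=0$. For a constrained layer, the required equation is
$$\delta u^*=z,\qquad z:=\Phi(\kappa_0,\dots,\kappa_q,*)+(-1)^qu(x_e,\kappa_0,\dots,\kappa_q).$$
By induction on the layers, the arguments of $\Phi$ are invariant functions or earlier functions $u^*$. So $z$ has degree $O(1)$ along $K$. The cocycle identity for $\Phi$ on $(\kappa_0,\dots,\kappa_{q+1},*)$ reads
$$\delta\big(\Phi(\cdot,*)\big)+(-1)^q\Phi=0.$$
Together with $\delta u=\Phi$, this gives $\delta z=0$ almost everywhere. Lemma 3.3(a), applied to each coordinate on each parameter cell, supplies $u^*$. There are $O(1)$ layers, so all the degrees are bounded by some $d(p,k)$.

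The vertex $y^*(x)$ assigned to $*$ has as its coordinates the functions $u^*$ from the layers of degree zero. Each is a function on some $X_a$ with $a\subsetneq[k]$, and has degree at most $d$ along $K$. The parameters have degree zero along $K$. Almost surely, $y^*(x)$ is joined by an edge to $y(x,\kappa_0)$. So we may replace $y(x,\kappa_0)$ by $y^*(x)$ in (5.1). Since $d$ does not depend on $\varepsilon$, the theorem follows. ∎

**Proof of Theorem B.** The box norm of $f(h_1+\dots+h_k)$ equals $\|f\|_{U(H_1,\dots,H_k)}$. So the first inequality is Cauchy–Schwarz.

If the second assertion fails, there is a sequence of examples $f_n$ with norm at least $\alpha$ and $\|f_n\|_*\to0$. Take ultraproducts, and let $N$ be the ultraproduct of the spaces $\mathbb F_p^n$. Apply Theorem 5.1 to $X_i=H_i\oplus N$ and the acting space $K\oplus N$, where $(\kappa,\nu)$ translates $X_i$ by $(\kappa_i,\nu)$. The summand $N$ ensures that the images are infinite.

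The function $\tilde f=f(h_1+\dots+h_k)$ is invariant and has positive box norm. By (2.1), its projection to $Z_{\{x_1,\dots,x_k\}}$ is nonzero. By Theorem 5.1 and Fourier expansion, $\tilde f$ has nonzero correlation with some $\chi(Q_1+\dots+Q_k)$, where $Q_i$ is internal, omits $x_i$, and has degree at most $d$ along $K\oplus N$. Return to the finite spaces and fix the $N$-coordinates by averaging. This bounds $\|f_n\|_*$ away from zero along the ultrafilter, a contradiction. ∎

**Proof of Theorem A.** Suppose first that $G=\sum H_i$. Take the $Q_i$ from Theorem B, and let $s$ be a linear section of the sum map. For some $\kappa\in K$, the correlation is at least as large on $s(G)+\kappa$. Put $P_i(x)=Q_i(s(x)+\kappa)$.

Let $\iota_i$ be the inclusion of $H_i$ in $H_1\times\dots\times H_k$. For $h\in H_i$, the vector $s(h)-\iota_i(h)$ lies in $K$ and depends linearly on $h$. Since $Q_i$ omits the $i$th variable,
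$$P_i(x+h)=Q_i\big(s(x)+\kappa+s(h)-\iota_i(h)\big).$$
Thus $P_i$ has degree at most $d$ along $H_i$.

In general, $f$ has norm at least $\alpha/2$ on a proportion at least $\alpha^{2^k}/2$ of the cosets of $\sum H_i$. Choose the $P_i$ separately on these cosets, and take them to be zero elsewhere. Adding a constant to $P_1$ on a coset rotates its contribution by a $p$th root of unity. Choose a random direction in $\mathbb C$, and on each coset choose the constant that maximizes the component in that direction. The expected component is at least $2/\pi$ times the modulus. Summing over the cosets proves the theorem. ∎

## 6. Proof of Theorem C

Let $p$ be odd and $V=\mathbb F_p^n$. Let $G$ be $V^4$ modulo the diagonal, with variables $\kappa_0,\dots,\kappa_3$, and let $H_0,\dots,H_3$ be the images of the four factors. Put
$$a=\kappa_1-\kappa_0,\qquad b=\kappa_2-\kappa_1,\qquad c=\kappa_3-\kappa_2.$$
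Writing $[t]\in\{0,\dots,p-1\}$ for the representative of $t\in\mathbb F_p$, define
$$z_0(a,b,c)=\sum_{j=1}^na_j\Big\lfloor\frac{[b_j]+[c_j]}p\Big\rfloor\in\mathbb F_p.$$
Each summand is a finite analogue of Austin's example $\lfloor\{\theta_1\}+\{\theta_2\}\rfloor\theta_3$ in [A1]. It is the cup product of a linear $1$-cocycle with the carry $2$-cocycle, so $\delta z_0=0$. Fixing $\kappa_4$ in this identity expresses $z_0$ as a sum of functions on $V^4$ that each omit a variable. Hence $f_n=\chi(z_0)$ has $U(H_0,\dots,H_3)$-norm $1$.

Suppose that the conjectured correlation is bounded below for infinitely many $n$.

**Reduction to a cocycle.** The sums $L$ are the $H_i$, the $H_i+H_j$, and $G$, with $m(L)=1,2,4$ respectively. A phase that is affine on each coset of $H_i\oplus H_j$ is a product of an $H_i$-invariant function and an $H_j$-invariant function. So $f_n$ correlates with $\chi(P)\prod_iu_i$, where $u_i$ is $H_i$-invariant and $P$ is a non-classical polynomial of degree at most $3$ on $G$.

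By the classification in [TZ2], $P$ is a constant plus integer multiples of monomials $\prod[t_j]^{i_j}/p^{m+1}$ with $0<\sum i_j\le3-m(p-1)$. Since $p$ is odd, a monomial with $m\ge1$ involves only one coordinate. In the variables $\kappa_i-\kappa_0$, we may therefore absorb all of $P$ into the $u_i$, except for a trilinear form $\beta(\kappa_1-\kappa_0,\kappa_2-\kappa_0,\kappa_3-\kappa_0)$. Up to further absorbable terms, this equals $\beta(a,b,c)$, which is a cocycle. Put $z=z_0+\beta(a,b,c)$, regarded as $\mathbb T$-valued.

Let $K$ be the ultraproduct of these spaces $V$, and use §4 with $k=4$, $X_i=K$ and $e=\emptyset$. On $\Omega_{\emptyset,3}$ we have $\mathbb E(\chi(z)|D)\ne0$. By Step 2, $z$ is $D$-measurable. This $D$ equals $\mathcal C^1$ for $\mathcal C=I_{\emptyset,2}$, which is approximable by Proposition 4.1. Since $I_{\emptyset,-1}$ is trivial, Step 1 gives
$$z=\Phi+\delta g\quad\text{almost everywhere}.$$
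Here $g$ is invariant, and $\Phi$ is a $3$-cocycle on a model whose layers have degrees $1$ and $2$.

**The cocycle is trivial on a large subspace.** The constrained layers of degree $1$ come first. The first satisfies $\delta u=0$. By Lemma 3.1(b), applied to $EV$ with $\Gamma=V$, this $u$ agrees almost everywhere with an internal linear function of $\kappa_1-\kappa_0$. Restrict to its kernel. There the next such layer also satisfies $\delta u=0$, because its defining cocycle is normalized. Continuing, we find an internal subspace $K'$ of finite index on which all these layers vanish almost everywhere.

Let $\mathcal Y'$ be the part of the model where these layers vanish. It is built from fibrations whose fibres are contractible or of the form $\mathrm K(\mathbb F_p^r,2)$. So it is simply connected, and $\pi_3(\mathcal Y')=0$. For simply connected spaces, the Hurewicz map $\pi_3\to H_3$ is surjective. Hence $H^3(\mathcal Y',\mathbb T)=0$.

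It follows that on $K'$, the cocycle $z$ agrees almost everywhere with the coboundary of an invariant function. Lift that function internally, and apply Lemma 3.1(a) to the difference. We conclude that, for infinitely many $n$, $z$ is an exact group coboundary on a subspace $V'\le\mathbb F_p^n$ of bounded codimension.

**The contradiction.** For $v\in V'$, consider $\sum_{i=0}^{p-1}z(v,iv,v)$. For a coboundary
$$g(b,c)-g(a+b,c)+g(a,b+c)-g(a,b),$$
this sum telescopes to zero. The contribution of $\beta$ is $\binom p2\beta(v,v,v)=0$, since $p$ is odd. Also,
$$\sum_{i=0}^{p-1}\Big\lfloor\frac{[iv_j]+[v_j]}p\Big\rfloor=\sum_{i=0}^{p-1}\frac{[iv_j]+[v_j]-[(i+1)v_j]}p=[v_j],$$
so the contribution of $z_0$ is $v\cdot v$. Thus $v\cdot v=0$ throughout $V'$. By polarization, $V'\subseteq V'^{\perp}$, and so $\dim V'\le n/2$. This contradicts bounded codimension. ∎
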